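\documentclass{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ad}{ad}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{example}{Example}[section]

\numberwithin{equation}{section}

\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cT}{{\mathcal T}}
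\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\sD}{{\mathsf D}}
\newcommand{\DD}{D\mspace{-1.5mu}D}

\begin{document}

\title[The FMS anomaly as a central charge]{The Faddeev--Mickelsson--Shatashvili anomaly \\ as a central charge}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
In more than one space dimension, the Faddeev--Mickelsson--Shatashvili anomaly is a non-central extension of the gauge group, defined through free fermions in a background field. We show that it is also a central charge, which exists in every local theory with conserved currents of a semisimple group. In $3+1$ dimensions a universal fourfold commutator of smeared charges is a number, and for Weyl fermions this number is the Dixmier--Douady class of the anomaly gerbe. A similar result holds in every odd space dimension. For the non-abelian anomaly we deduce 't~Hooft's matching condition from the Wightman axioms, and a Nielsen--Ninomiya theorem for lattice systems with arbitrary short range interactions.
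\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec:intro}

When Weyl fermions are quantised in an external gauge potential, the commutators of the Gauss law generators acquire an extra term, the Faddeev--Mickelsson--Shatashvili (FMS) anomaly \cite{FS84, Fad84, Mic85}. In one space dimension this term is the level of an affine Kac--Moody algebra. The level is a commutator of two currents, so it makes sense in any theory which has currents. It can be read off from a vacuum expectation value, and it therefore survives limits.

In three space dimensions the extra term is a multiple of $\int \tr A[dX,dY]$, a function on the space $\cA$ of gauge potentials. The gauge group $\cG$ is replaced by an extension
\begin{equation}
\label{eq:extension}
1 \to \Map(\cA, U(1)) \to \widehat\cG \to \cG \to 1,
\end{equation}
which is not central and which acts on a bundle of Fock spaces over $\cA$. Equivalently there is a gerbe on $\cA/\cG$. Its Dixmier--Douady class was computed over the reals in \cite{CarMicMur}, and identified with the lifting obstruction for \eqref{eq:extension} in \cite{HMSV}. What should replace the highest weight representations of affine algebras is a long-standing question \cite{Pic, Mic08}.

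Each of these descriptions uses a family of Dirac operators. Yet the main applications of anomalies are to interacting theories, where there is no such family. According to 't~Hooft \cite{tH}, the anomaly is the same at short and long distances and is incompatible with a mass gap. The standard derivations \cite{FSBY, ColGro} assume an anomalous Ward identity for time-ordered products. This is a hypothesis on contact terms, which the axioms of field theory do not supply. It is also expected that no interaction can produce an anomalous multiplet from a lattice system with on-site symmetry, but the theorem of Nielsen and Ninomiya \cite{NN, Fri} covers free fermions only.

Our aim is to show that the anomaly is a central charge in higher dimensions too, and to use this to prove both statements for the non-abelian anomaly. Take $G = SU(N)$ with $N \geq 3$, and let $e_a$ be a basis of its Lie algebra. Let $f_0, \dots, f_4$ be a partition of unity on $\RR^3$ modelled on the five vertices of a triangulated three-sphere, with $f_0 = 1$ near infinity. Write $Q_i(x)$ for the charge density in the direction $x$, smeared with $f_i$ and averaged over a short time. If $\omega$ is the invariant antisymmetric five-tensor, suitably normalised, we prove that in every Wightman theory with $G$-currents
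\begin{equation}
\label{eq:intro-main}
\sum_{\sigma \in S_4} \sgn(\sigma)\, \omega^{abcde}\,
\Big[Q_{\sigma 1}(e_a), \big[Q_{\sigma 2}(e_b), [Q_{\sigma 3}(e_c), Q_{\sigma 4}([e_d,e_e])]\big]\Big] = 2\pi i\, k \cdot 1.
\end{equation}
This is an identity of operators, and the real number $k$ is independent of all choices. No background field, equal-time limit or time-ordered product is involved. For a general semisimple $G$ and odd space dimension $n$, a commutator of $n+1$ charges gives a homomorphism $k \colon \pi_{n+2}(G) \to \RR$ (Theorem \ref{T:central} and Proposition \ref{P:scalar}). For Weyl fermions $k$ is the FMS class, evaluated on $\pi_3(\cA/\cG) = \pi_{n+2}(G)$ (Theorem \ref{T:Weyl}).

The left side of \eqref{eq:intro-main} can be placed in any region, of any size. It follows that $k$ is the same in the ultraviolet and the infrared, is unchanged by switching on an interaction, and vanishes if there is a mass gap (Theorem \ref{T:matching}). It also follows that $k = 0$ in every scaling limit of lattice systems with on-site symmetry and short range interactions of any strength (Theorem \ref{T:lattice}).

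Several ingredients have earlier sources. The differential graded Lie algebra that we use is a subalgebra of one introduced by Alekseev and \v{S}evera \cite{AleSev}, who related central extensions of theirs to the FMS algebra. It also appears in Leibniz homology \cite{Pir, Mos}. Dividing a charge among the sets of a cover, and applying \v{C}ech descent to the pieces, is the method of Kapustin and Sopenko \cite{KapSop} and of \cite{AKY} for gapped lattice states. Kapustin and Xu \cite{KapXu} define anomalies without a Lagrangian from the groups of localised symmetries of a theory. The new point here is that for semisimple $G$ the descent can be done with commutators of the currents alone. The invariant is then a linear functional of one correlation function, and this is why it passes to limits. Double commutators of currents in $3+1$ dimensions were studied in connection with the Jacobi identity, see \cite{Lev}. On the lattice, earlier results with interactions concern the fermion propagator \cite{Sha}, weak coupling \cite{GMP}, or the anomaly of the lattice symmetry action itself \cite{FidXu, KapSop2, Liu}.

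For $n = 3$ and semisimple $G$ the number $k$ captures the whole perturbative gauge anomaly. It does not see anomalies involving $U(1)$ factors, or torsion anomalies such as Witten's, and we make no claim about these.

In Section \ref{sec:Lie} we attach a Lie polynomial to each element of $\pi_{n+2}(G)$. In Section \ref{sec:central} we evaluate it on a current and prove that the result is central. Section \ref{sec:Weyl} identifies it with the FMS class, and Section \ref{sec:matching} contains the applications and some open problems.

\section{Lie polynomials and the homotopy groups of $G$}
\label{sec:Lie}

Throughout, $n = 2l-1$ is odd and $m = n+1 = 2l$. We fix a compact simply connected Lie group $G$, with Lie algebra $\fg$ and basis $e_a$. Repeated indices are summed.

\subsection{Alternating Lie polynomials}

Let $F = \bigoplus_{j \geq 1} F_j$ be the free graded Lie algebra on generators $I(x)$ of degree one, linear in $x \in \fg$. We regard $F_j$ as a subspace of $\fg^{\otimes j}$. The adjoint action of $\fg$ extends to $F$, and
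$$
L = \fg \ltimes F, \qquad dx = 0, \qquad dI(x) = x
$$
is a differential graded Lie algebra with $\fg$ in degree zero. Note that $dF_2 = 0$, because $d[I(x), I(x')] = I([x,x']) + I([x',x])$.

Let $\cL$ be a Lie algebra and let $q_1, \dots, q_j \colon \fg \to \cL$ be linear maps. With anticommuting variables $\theta_1, \dots, \theta_j$ there is a homomorphism
$$
\phi \colon F \to \Lambda[\theta_1, \dots, \theta_j] \otimes \cL, \qquad \phi(I(x)) = \sum_i \theta_i\, q_i(x).
$$
For $w \in F_j$ we define $w(q_1, \dots, q_j) \in \cL$ by $\phi(w) = \theta_1 \cdots \theta_j\, w(q_1, \dots, q_j)$. This expression is multilinear and alternating in the $q_i$. It is a sum of Lie monomials, each containing exactly one value of each $q_i$.

For a representation $\rho$ of $\fg$, let $\rho(w)$ be the image of $w$ under the map $x_1 \otimes \dots \otimes x_j \mapsto \rho(x_1) \cdots \rho(x_j)$. For operators $X_i$ write $[X_1, \dots, X_j] = \sum_\sigma \sgn(\sigma) X_{\sigma 1} \cdots X_{\sigma j}$. Then
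\begin{equation}
\label{eq:factor}
w(q_1, \dots, q_j) = [X_1, \dots, X_j] \otimes \rho(w) \qquad \text{if } q_i(x) = X_i \otimes \rho(x).
\end{equation}
Every $z \in F_m$ can be written as $z = [I(e_a), w^a]$ with $w^a \in F_n$, and then
\begin{equation}
\label{eq:outer}
z(q_1, \dots, q_m) = \sum_i (-1)^{i-1} \big[q_i(e_a), w^a(q_1, \dots, \widehat{q_i}, \dots, q_m)\big].
\end{equation}

The differential describes what happens when one argument is the total charge.

\begin{lemma}
\label{L:charge}
Let $w \in F_j$ with $j \geq 2$. If $[q_1(x), q_i(x')] = q_i([x,x'])$ for $i = 2, \dots, j$ and all $x, x'$, then
$$
w(q_1, \dots, q_j) = (dw)(q_2, \dots, q_j).
$$
\end{lemma}

\begin{proof}
Let $\cL_0$ be the free Lie algebra on $j-1$ copies of $\fg$. Suppose first that $\cL = \fg \ltimes \cL_0$ and that the $q_i$ are the $j$ inclusions of $\fg$. Then $\phi$ extends to $L$ by $\phi(x) = x$, and $\phi \circ d = (\partial/\partial\theta_1) \circ \phi$, as one checks on generators. Comparing coefficients of $\theta_2 \cdots \theta_j$ gives the formula.

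In general $q_2, \dots, q_j$ define a homomorphism $\pi \colon \cL_0 \to \cL$, and the hypothesis gives $\pi([x, v]) = [q_1(x), \pi(v)]$ for all $v \in \cL_0$. So $\pi$ carries each monomial in the first case to the corresponding monomial in $\cL$.
\end{proof}

\subsection{Cycles and their traces}

A unitary representation $\rho$ of $G$ induces a homomorphism
$$
\rho_* \colon \pi_{m+1}(G) \to \pi_{m+1}(U(\infty)) = \ZZ.
$$
If $\vartheta$ is the Maurer--Cartan form of $G$, then \cite{BotSee}
\begin{equation}
\label{eq:Bott}
\int_\xi \tr \rho(\vartheta)^{m+1} = \pm (2\pi i)^{l+1} \frac{(m+1)!}{l!}\, \rho_*(\xi), \qquad \xi \in \pi_{m+1}(G).
\end{equation}
In this section $\pm$ is a sign depending only on $m$. For $m = 4$, $G = SU(N)$ with $N \geq 3$, and $\xi$ a generator, $\rho_*(\xi)$ is the cubic anomaly coefficient of $\rho$.

\begin{proposition}
\label{P:cycles}
There is an isomorphism $\pi_{m+1}(G) \otimes \RR \simeq H_m(L)$. If $z_\xi \in F_m$ is a cycle representing the image of $\xi$, then for every unitary representation $\rho$
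\begin{equation}
\label{eq:trace}
\tr \rho(z_\xi) = \pm (2\pi i)^{l+1} \frac{m!}{l!}\, \rho_*(\xi).
\end{equation}
\end{proposition}

\begin{proof}
Let $C^*(L)$ be the Chevalley--Eilenberg algebra of $L$. It is the free graded commutative algebra on the duals of the $L_j$, placed in degree $j+1$.

Firstly, restriction $C^*(L) \to C^*(\fg)$ is a quasi-isomorphism. To see this give $L_j^*$ weight $j$, so that the kernel is the part of positive weight. The part of the differential coming from the bracket preserves weight, and the part coming from $d$ raises it. Each degree is finite dimensional, so it is enough to show that the kernel is acyclic when $d$ is set to zero. Since $F$ is free, its cohomology is $\RR$ in weight zero and $\fg^*$ in weight one. By the Hochschild--Serre spectral sequence the cohomology in positive weight is therefore $H^*(\fg, \fg^*)$, which vanishes because $\fg$ is semisimple.

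Secondly, $L' = \bigoplus_{j \geq 2} F_j$ is a differential ideal with acyclic quotient. Hence $L' \to L$ is a quasi-isomorphism, and so is $C^*(L) \to C^*(L')$. Now $C^*(L')$ is a simply connected Sullivan algebra. The generators of its minimal model are the cohomology of the linear part of the differential \cite{FHT}, so those of degree $m+1$ are dual to $H_m(L') = H_m(L)$. Its cohomology is $H^*(\fg) = H^*(G, \RR)$, which is free, so the minimal model is the cohomology itself. The indecomposables of $H^*(G, \RR)$ are dual to $\pi_*(G) \otimes \RR$. We obtain the isomorphism, characterised by
\begin{equation}
\label{eq:pairing}
\gamma_{\mathrm{lin}}(z_\xi) = \int_\xi \gamma|_\fg
\end{equation}
for all cocycles $\gamma \in C^{m+1}(L)$. Here $\gamma_{\mathrm{lin}} \in F_m^*$ is the linear part of $\gamma$.

It remains to find the cocycle belonging to $\rho \colon \fg \to \End V$. Let $B$ be the free associative algebra over $\CC$ on one generator $s$ of degree one, with $ds = 1$. Its quotient $B/[B,B]$ by graded commutators has basis $1, s, s^3, s^5, \dots$. The assignments $x \mapsto \rho(x)$ and $I(x) \mapsto s\rho(x)$ define a morphism $L \to B \otimes \End V$, which sends $w \in F_j$ to $s^j \rho(w)$. Let $\Theta \in C^*(L) \otimes B \otimes \End V$ be the image of the tautological Maurer--Cartan element. It is a formal power series in $s$, and $\sD\Theta + \Theta^2 = 0$ for the total differential $\sD$.

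Let $\Tr$ be the trace with values in $C^*(L) \otimes B/[B,B]$. We have $\Tr \Theta = 0$ because $L = [L,L]$. The element $g = 1 + s\Theta$ has total degree zero, and $\sD g = \Theta + s\Theta^2 = g\Theta$. Therefore
$$
\sD \Tr \log g = \Tr(g^{-1} \sD g) = \Tr \Theta = 0.
$$
As $s^m$ and $s^{m+2}$ vanish in $B/[B,B]$, the coefficient $\gamma$ of $s^{m+1}$ in $\Tr \log g$ is a cocycle of degree $m+1$. Its linear part comes from $s\Theta$ and is $w \mapsto \pm \tr \rho(w)$. Its restriction to $\fg$ comes from $(s\Theta)^{m+1}$ and is $\pm (m+1)^{-1} \tr \rho(\vartheta)^{m+1}$. Now \eqref{eq:trace} follows from \eqref{eq:pairing} and \eqref{eq:Bott}.
\end{proof}

The forms $\tr \rho(\vartheta)^{m+1}$ span the primitive classes of degree $m+1$, so the traces \eqref{eq:trace} determine the homology class of a cycle.

\begin{example}
\label{E:explicit}
For $m = 2$ the cycles $z_\xi$ may be taken to be the Casimir elements. For $m = 4$, let $\omega \in \Lambda^5 \fg$ be invariant and put
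$$
z = \omega^{abcde}\, \Big[I(e_a), \big[I(e_b), [I(e_c), I([e_d,e_e])]\big]\Big].
$$
To see that $z$ is a cycle we work in $C^*(\fg) \otimes L$, with $\delta$ the differential of the first factor. Let $u = \vartheta^a I(e_a)$ and $v_j = (\ad u)^j \delta u$. Then $du = -\vartheta$ and $[\vartheta, u] = -2v_0$, and the Jacobi identity gives $[\vartheta, v_0] = 0$ and $[u, dv_0] = 0$. Thus $\ad \vartheta = -2\delta$ on all the $v_j$, and $dv_{j+1} = 2\delta v_j + [u, dv_j]$. We find in turn
$$
dv_1 = 0, \qquad dv_2 = 2[v_0,v_0], \qquad \delta v_2 = \tfrac32 [u,[v_0,v_0]], \qquad dv_3 = \tfrac{10}{3}\, \delta v_2.
$$
Now $z$ is a multiple of $v_3$ evaluated on $\omega$, and $\omega$ annihilates $\delta$-exact terms. Hence $dz = 0$. Expanding the brackets gives $\rho(z) = 16\, \omega^{abcde} \rho(e_a) \cdots \rho(e_e)$. So $z$ represents $\xi$ when $\omega$ is a fixed multiple of the Hurewicz image of $\xi$. This is the polynomial in \eqref{eq:intro-main}.
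\end{example}

\section{The central charge of a current}
\label{sec:central}

\subsection{Currents}

Fix a speed $c > 0$. We call two subsets of the spacetime $\RR \times \RR^n$ \emph{separated} if $|y - y'| > c|t - t'|$ for all $(t,y)$ in the first and $(t',y')$ in the second. The letter $\alpha$ always denotes a function in $C_c^\infty(\RR)$ with $\int \alpha = 1$.

\begin{definition}
\label{D:current}
A \emph{current} with values in a real Lie algebra $\cL$ is a bilinear map $J \colon \Omega^1_c(\RR \times \RR^n) \times \fg \to \cL$ with the following properties.
\begin{enumerate}
\item $J(d\lambda, x) = 0$ for every compactly supported smooth function $\lambda$.
\item $[J(A,x), J(A',x')] = 0$ if $A$ and $A'$ have separated supports.
\item If $\chi \in C_c^\infty(\RR^n)$ and $\supp \alpha \times \supp(1-\chi)$ is separated from $\supp A$, then
$$
[J(\chi \alpha\, dt, x), J(A, x')] = J(A, [x,x']).
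$$
\end{enumerate}
\end{definition}

The three conditions say that the current is conserved, is local, and transforms in the adjoint representation under its own charges. A current for one speed is a current for any greater speed. For $w \in F_j$ we abbreviate $w(J(A_1, \cdot), \dots, J(A_j, \cdot))$ to $w(A_1, \dots, A_j)$.

\begin{lemma}
\label{L:cluster}
Let $T$ be a compact interval of length $|T| > 0$, and let $A_i$ be supported in $T \times S_i$. If no set of diameter at most $jc|T|$ meets all of $S_1, \dots, S_j$, then $w(A_1, \dots, A_j) = 0$ for all $w \in F_j$.
\end{lemma}

\begin{proof}
By a partition of unity we may assume that each $S_i$ is compact, non-empty and of diameter at most $c|T|/j$. Join $i$ to $i'$ when $\dist(S_i, S_{i'}) \leq c|T|$. If this graph were connected, the union of the $S_i$ would have diameter at most $jc|T|$. So the $A_i$ fall into two non-empty families whose currents commute with each other. A Lie monomial which involves both families vanishes.
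\end{proof}

\subsection{The central element}

By a \emph{partition} we mean a smooth partition of unity $f = (f_0, \dots, f_m)$ on $\RR^n$ such that $f_1, \dots, f_m$ have compact support and the $m+1$ supports have no common point. It defines a map from $S^n = \RR^n \cup \{\infty\}$ to the boundary of the $m$-simplex, and so has a degree. The simplex has volume $1/m!$, and Stokes' theorem gives
\begin{equation}
\label{eq:degree}
\int_{\RR^n} f_1\, df_2 \wedge \dots \wedge df_m = \frac{\deg f}{m!}.
\end{equation}
Let $S_0, \dots, S_m$ be closed sets with no common point, of which $S_1, \dots, S_m$ are compact. An interval $T$ is \emph{short} for these sets if no set of diameter at most $(m+1)c|T|$ meets all of them. By compactness every sufficiently small interval is short. We call $\alpha$ short for $f$ if it is supported in an interval which is short for the supports of the $f_i$.

\begin{theorem}
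\label{T:central}
Let $J$ be a current, $f$ a partition of degree one, and $\alpha$ short for $f$. For $\xi \in \pi_{n+2}(G)$ put
\begin{equation}
\label{eq:K}
K_\xi = z_\xi(f_1 \alpha\, dt, \dots, f_m \alpha\, dt) \in \cL.
\end{equation}
Then $K_\xi$ is independent of $f$, of $\alpha$ and of the choice of the cycle $z_\xi$, and is additive in $\xi$. It lies in the Lie algebra generated by the currents supported in any given non-empty open set of spacetime, and it commutes with every $J(A,x)$.
\end{theorem}

\begin{proof}
Write $z = z_\xi$, and $K(f,\alpha)$ for the right side of \eqref{eq:K}.

\emph{Step 1: moving charge between two regions.} Let $S_0, \dots, S_m$ be as above, let $T$ be short for them, and let $\alpha$ be supported in $T$. Put $A_* = \chi \alpha\, dt$, where $\chi = 1$ on a ball so large that condition (3) of Definition \ref{D:current} applies to all forms supported in $T \times (S_1 \cup \dots \cup S_m)$. Consider tuples $(A_0, \dots, A_m)$ with sum $A_*$ and with $A_i$ supported in $T \times S_i$. Since $dz = 0$, Lemma \ref{L:charge} gives $z(A_*, A_1, \dots, \widehat{A_i}, \dots, A_m) = 0$ for $i \geq 1$. As $z$ is alternating, this says that
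\begin{equation}
\label{eq:omit}
z(A_1, \dots, A_m) = (-1)^i\, z(A_0, \dots, \widehat{A_i}, \dots, A_m), \qquad i = 0, \dots, m.
\end{equation}
Now let $i \neq j$ and let $B$ be supported in $T \times (S_i \cap S_j)$. Add $B$ to $A_i$ and subtract it from $A_j$. In the version of \eqref{eq:omit} which omits $A_j$, the change is $\pm z$ evaluated on $B$ and the $A_h$ with $h \neq i, j$. A set which meets $S_i \cap S_j$ and all these $S_h$ meets all of $S_0, \dots, S_m$. So the change is zero by Lemma \ref{L:cluster}, and such a move preserves $z(A_1, \dots, A_m)$.

\emph{Step 2: nearby choices.} Let $f$ and $f'$ be partitions with $f_i$ and $f_i'$ supported in $S_i$, and let $\alpha$ and $\alpha'$ be supported in $T$. Put $\beta(t) = \int_{-\infty}^t (\alpha' - \alpha)$ and
$$
B_{ij} = (f_i' f_j - f_i f_j')\, \alpha'\, dt + \beta\, (f_i\, df_j - f_j\, df_i).
$$
Then $B_{ij} = -B_{ji}$ is supported in $T \times (S_i \cap S_j)$, and for $i \geq 1$
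$$
f_i' \alpha'\, dt = f_i \alpha\, dt + \sum_j B_{ij} + d(\beta f_i).
$$
Start from $A_i = \chi f_i \alpha\, dt$ and make the moves $B_{ij}$ for $i < j$. By Step 1 and conservation of the current, $K(f,\alpha) = K(f',\alpha')$. In particular we can narrow $\alpha$ and then translate it in small steps, so $K(f,\alpha)$ does not depend on the short function $\alpha$. We denote it by $K(f)$. We have also shown that $K(f) = K(f')$ whenever the sets $\supp f_i \cup \supp f_i'$ have no common point.

\emph{Step 3: arbitrary partitions.} By Hopf's theorem, two partitions of degree one are joined by a continuous homotopy $h^r$, $0 \leq r \leq 1$, of maps to the boundary of the simplex, constant outside a compact set. Fix $0 < \epsilon < 1/(m+1)$. For each $r$ the open sets $\{h^r_i > \epsilon\}$ cover $\RR^n$, and we choose a smooth partition of unity $f^r$ subordinate to them. When $r'$ is close to $r$, both $f_i^r$ and $f_i^{r'}$ are supported in $\{h^r_i > 0\}$, and these sets have no common point. So $K(f^r)$ is locally constant in $r$. Step 2 also gives $K(f^0) = K(h^0)$ and $K(f^1) = K(h^1)$.

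\emph{Step 4: the remaining claims.} If $z = dw$, then in the notation of Step 1
$$
z(A_1, \dots, A_m) = w(A_*, A_1, \dots, A_m) = w(A_0, A_1, \dots, A_m) = 0
$$
by Lemmas \ref{L:charge} and \ref{L:cluster}. So $K_\xi$ depends only on the class of $z_\xi$, and is additive. After dilating and translating $f$ and $\alpha$, the forms in \eqref{eq:K} are supported in any given open set. Choosing this set to be separated from $\supp A$ shows that $K_\xi$ commutes with $J(A,x)$.
\end{proof}

\subsection{Wightman theories}

By a \emph{Wightman theory} we shall mean one satisfying the axioms of \cite{StrWig}, with a unique vacuum $\Omega$, whose fields include a skew-symmetric Bose field $J$ which is a current in the sense of Definition \ref{D:current}. Here $\cL$ consists of operators on the common invariant domain of the fields. The symmetry may be spontaneously broken.

\begin{proposition}
\label{P:scalar}
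In a Wightman theory $K_\xi = 2\pi i\, k(\xi) \cdot 1$ for a homomorphism $k \colon \pi_{n+2}(G) \to \RR$.
\end{proposition}

\begin{proof}
By Theorem \ref{T:central}, $K_\xi$ commutes with translations, so $K_\xi \Omega$ is a multiple of $\Omega$. The multiple is imaginary because $K_\xi$ is skew-symmetric. Since $K_\xi$ can be localised anywhere, it commutes with every field smeared with a compactly supported function. It is therefore a scalar on a dense subspace, and by skew-symmetry on the whole domain.
\end{proof}

We call $k$ the \emph{central charge} of the theory. By \eqref{eq:K} it is a finite linear combination of values of the $m$-point function of the charge density. It is additive under tensor products of theories, because $K_\xi$ is a Lie polynomial.

\section{The central charge and the Faddeev--Mickelsson--Shatashvili gerbe}
\label{sec:Weyl}

Let $\rho$ be a unitary representation of $G$ on $V$. Consider first the trivial $G$-bundle on $S^n$, and let $\cG$ be the based gauge group. Then $\pi_3(\cA/\cG) = \pi_2(\cG) = \pi_{n+2}(G)$. By \cite{CarMicMur}, the real Dixmier--Douady class $\DD_\rho$ of the FMS gerbe is the degree three part of the integral over $S^n$ of the Chern character of the universal bundle. Its value on $\xi$ is therefore the integral of the Chern character of the bundle on $S^{n+3}$ with clutching function $\rho \circ \xi$. With suitable orientations,
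$$
\langle \DD_\rho, \xi \rangle = \rho_*(\xi).
$$

Next we recall the current of the free Weyl field on $\RR^n$, with no background potential. Let $\gamma^1, \dots, \gamma^n$ be the Hermitian generators of an irreducible Clifford module $\Sigma$. The two such modules are the two chiralities. Let $D = -i\gamma^j \partial_j$ on $L^2(\RR^n, \Sigma)$, let $P$ be its negative spectral projection, and put $P^\perp = 1 - P$. A bounded operator $X$ on $L^2(\RR^n, \Sigma \otimes V)$ with $[P, X]$ Hilbert--Schmidt has a normal ordered second quantisation $d\Gamma(X)$ on the Fock space. Its vacuum expectation value is zero, and \cite{Lun}
\begin{equation}
\label{eq:Lundberg}
\begin{aligned}
{[d\Gamma(X), d\Gamma(Y)]} &= d\Gamma([X,Y]) + \kappa(X,Y), \\
\kappa(X,Y) &= \Tr (P X P^\perp Y P - P Y P^\perp X P).
\end{aligned}
\end{equation}
The Weyl current is the Wick product
$$
J(A,x) = d\Gamma \Big( \int e^{itD} (A_t + \gamma^j A_j)\, e^{-itD}\, dt \otimes \rho(x) \Big), \qquad A = A_t\, dt + A_j\, dy^j.
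$$
It is standard that this defines a Wightman theory in our sense. We wish to show the following.

\begin{theorem}
\label{T:Weyl}
The central charge of the free Weyl field in the representation $\rho$ is
$$
k(\xi) = \pm \rho_*(\xi) = \pm \langle \DD_\rho, \xi \rangle.
$$
The sign depends only on $n$ and the chirality, and is opposite for the two chiralities.
\end{theorem}

The constant which appears in the proof is that of the trace formula of Helton and Howe \cite{HelHow}. The time averages in $J$ are not Toeplitz operators, so we compute it directly.

\begin{proof}
Take $\alpha$ even, and write $\hat f = \int \alpha(t) e^{itD} f e^{-itD}\, dt$. Let $z_\xi = [I(e_a), w^a]$. Both entries of this bracket are odd, so $\tr \rho(z_\xi) = 2 \tr \rho(e_a) \rho(w^a)$. Equations \eqref{eq:factor}, \eqref{eq:outer} and \eqref{eq:Lundberg} give
\begin{equation}
\label{eq:reduction}
2\pi i\, k(\xi) = \tfrac12 \tr \rho(z_\xi)\, \varphi(f), \qquad
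\varphi(f) = \sum_\sigma \sgn(\sigma)\, \kappa(\hat f_{\sigma 1}, \hat f_{\sigma 2} \cdots \hat f_{\sigma m}).
\end{equation}
By Theorem \ref{T:central} we may replace $f$ by $f^R(y) = f(y/R)$ and let $R \to \infty$.

\emph{Step 1: momentum space.} Now $D = \gamma \cdot p$ and $P$ are matrix functions of $p \in \RR^n$. Write $f_i(y) = \int \tilde f_i(\zeta) e^{i\zeta \cdot y}\, d\zeta$. Then $\hat f_i = \int \tilde f_i(\zeta) E_\zeta\, d\zeta$, where
$$
(E_\zeta \psi)(p + \zeta) = E(p+\zeta, p)\psi(p), \qquad E(p',p) = \int \alpha(t)\, e^{it\gamma \cdot p'} e^{-it\gamma \cdot p}\, dt.
$$
The matrix $E(p',p)$ is smooth with bounded derivatives, and $E_0 = 1$. Put $B_i = [E_{\zeta_1}, \dots, \widehat{E_{\zeta_i}}, \dots, E_{\zeta_m}]$. When $\sum \zeta_j = 0$ this operator shifts momentum by $-\zeta_i$, and we write $B_i(p, p+\zeta_i)$ for its matrix. Computing the traces from integral kernels gives
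$$
\varphi(f) = \int \delta(\zeta_1 + \dots + \zeta_m)\, \Phi(\zeta) \prod_i \tilde f_i(\zeta_i)\, d\zeta_i,
$$
where
\begin{equation}
\label{eq:Phi}
\Phi(\zeta) = \sum_i (-1)^{i-1} \int \tr \big( C(p+\zeta_i, p)\, B_i(p, p+\zeta_i) \big)\, dp
\end{equation}
and $C(p',p) = P(p')E(p',p) - E(p',p)P(p)$. The matrix $C(p',p)$ involves only the blocks of $E$ which connect positive to negative energy. These carry a factor $\int \alpha(t) e^{\pm it(|p| + |p'|)}\, dt$. Hence $\Phi$ is bounded. Moreover, for $|\zeta_i| \leq 1$ and $|p| \geq 2$ the integrand is smooth, and it decreases rapidly in $p$ together with all its derivatives.

\emph{Step 2: a surface term.} Let $\eta(p) = \eta_0(|p|/\Lambda)$ with $\Lambda \geq 2$, where $\eta_0$ is smooth, equal to $1$ on $[0,1]$ and zero on $[2,\infty)$. Insert $1 = \eta + (1-\eta)$ in \eqref{eq:Phi}. The contribution of $1 - \eta$ is smooth near $\zeta = 0$, and its Taylor coefficients tend to zero as $\Lambda \to \infty$. In the contribution of $\eta$ we shift the variable in the first term of $C$. Since $m$ is even, we have
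$$
\sum_i (-1)^{i-1} E_{\zeta_i} B_i = [E_{\zeta_1}, \dots, E_{\zeta_m}] = -\sum_i (-1)^{i-1} B_i E_{\zeta_i},
$$
and the contribution becomes
\begin{equation}
\label{eq:surface}
2 \int \eta \tr \big(P [E_{\zeta_1}, \dots, E_{\zeta_m}]\big)\, dp
+ \sum_i (-1)^{i-1} \int \big(\eta(p - \zeta_i) - \eta(p)\big) \tr (P E_{\zeta_i} B_i)\, dp.
\end{equation}
This is smooth in $\zeta$, so $\Phi$ is smooth near zero.

An antisymmetrised product of an even number of operators vanishes if one of them is $1$. So the first term of \eqref{eq:surface} is $O(|\zeta|^m)$. For an odd number we have $[1, X_2, \dots, X_n] = [X_2, \dots, X_n]$. Now $E_\zeta = 1 - \nabla_\zeta + O(|\zeta|^2)$, where
$$
\nabla = \int \alpha(t)\, e^{it\gamma \cdot p} \circ d \circ e^{-it\gamma \cdot p}\, dt
$$
is a connection on the trivial bundle with fibre $\Sigma$ over momentum space. If $\cF$ is its curvature, the antisymmetrised product of $n-1$ covariant derivatives is the form $\cF^{l-1}$ evaluated on their directions. So $B_i$ begins at order $n-1$, with the alternating sum of the values of $\cF^{l-1}$ on $n-1$ of its $n$ directions. It follows that \eqref{eq:surface} equals
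$$
\sum_j (-1)^{j-1} \int \big(d\eta \wedge \tr P\cF^{l-1}\big)(\zeta_1, \dots, \widehat{\zeta_j}, \dots, \zeta_m)\, dp + O(|\zeta|^m).
$$
When $\sum \zeta_j = 0$ the $m$ terms are equal, and their sum is
$$
m \det(\zeta_2, \dots, \zeta_m) \int_{\RR^n} d\eta \wedge \tr P\cF^{l-1}.
$$

\emph{Step 3: the Chern number.} We have $e^{-it\gamma \cdot p} = e^{it|p|} P + e^{-it|p|} P^\perp$ and $\int t \alpha(t)\, dt = 0$. Therefore $\nabla$ differs from $P \circ d \circ P + P^\perp \circ d \circ P^\perp$ by a form which decreases rapidly at infinity, with all its derivatives. As $\Lambda \to \infty$ the last integral thus tends to
$$
-\int_{S^{n-1}} \tr P (dP)^{n-1} = \pm (l-1)!\, (2\pi i)^{l-1}.
$$
Here we have used that the range of $P$ over the sphere is the Bott bundle, whose Chern character has integral $\pm 1$ according to the chirality. The Taylor coefficients of $\Phi$ do not depend on $\Lambda$, so
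$$
\Phi(\zeta) = \pm 2\, l!\, (2\pi i)^{l-1} \det(\zeta_2, \dots, \zeta_m) + O(|\zeta|^m).
$$

Replacing $f$ by $f^R$ replaces $\Phi(\zeta)$ by $R^n \Phi(\zeta/R)$. Since $|\Phi(\zeta)|$ is bounded by a multiple of $|\zeta|^n$, dominated convergence and \eqref{eq:degree} give
$$
\lim_{R \to \infty} \varphi(f^R) = \pm \frac{2\, l!\, (2\pi i)^{l-1}}{(2\pi i)^n} \int f_1\, df_2 \wedge \dots \wedge df_m = \pm \frac{2\, l!}{(2\pi i)^l\, m!}.
$$
Substituting this and \eqref{eq:trace} in \eqref{eq:reduction} yields $k(\xi) = \pm \rho_*(\xi)$.
\end{proof}

From now on we name the chiralities so that the positive one has the sign $+$. Weyl fields of positive and negative chirality in representations $\rho$ and $\rho'$ then have $k = \rho_* - \rho'_*$.

Representations detect $\pi_{n+2}(G) \otimes \RR$, so we obtain a counterpart of the affine Kac--Moody algebra in every odd dimension.

\begin{corollary}
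Let $\mathcal U$ be the Lie algebra generated by symbols $J(A,x)$ subject only to Definition \ref{D:current}. Then $\xi \mapsto K_\xi$ embeds $\pi_{n+2}(G) \otimes \RR$ in the centre of $\mathcal U$. The Fock space of a free Weyl field is a unitary positive energy representation of $\mathcal U$, in which this subspace acts by $2\pi i$ times the FMS class.
\end{corollary}

\section{Relation to anomaly matching and lattice fermions}
\label{sec:matching}

\subsection{Anomaly matching}

For $R > 0$ let $A^R$ be the push-forward of the one-form $A$ under dilation of spacetime by $R$. We say that a Wightman theory $\cT'$ is a \emph{scaling limit} of $\cT$ if, along some sequence of values of $R$, the $m$-point functions of the current $A \mapsto J(A^R, \cdot)$ of $\cT$ converge on each tuple of test forms to those of the current of $\cT'$. The sequence may tend to zero or to infinity. There is no wave function renormalisation, since condition (3) of Definition \ref{D:current} fixes the normalisation of a current.

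We also consider currents $J$ with values in a non-zero unital complex algebra $\cB$, with no assumption of translation invariance. Such a current is \emph{modelled on $\cT$} in a non-empty open set $O$ if there is a unital homomorphism to $\cB$, from the algebra generated by the currents of $\cT$ supported in $O$, which takes them to the corresponding values of $J$.

\begin{theorem}
\label{T:matching}
Let $\cT$ be a Wightman theory with central charge $k$.
\begin{enumerate}
\item Every scaling limit of $\cT$ has central charge $k$.
\item If for some $M > 0$ the vectors $J(A,x)\Omega$ have energy spectrum in $\{0\} \cup [M, \infty)$, then $k = 0$. In particular $k = 0$ if $\cT$ has a mass gap.
\item If a current is modelled on $\cT$ in one open set and on $\cT'$ in another, then $\cT'$ has central charge $k$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $A_i = f_i \alpha\, dt$ as in \eqref{eq:K}. The forms $A_i^R$ come from a dilated partition and a function which is short for it. Hence
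\begin{equation}
\label{eq:scale}
2\pi i\, k(\xi) = \langle \Omega, z_\xi(A_1^R, \dots, A_m^R)\, \Omega \rangle \qquad \text{for all } R > 0.
\end{equation}
Passing to the limit proves (1).

For (2), expand \eqref{eq:scale} by \eqref{eq:outer} into terms $\langle \Omega, [Q, W] \Omega \rangle$, where $Q = J(A_i^R, e_a)$ and $W$ is a skew-symmetric polynomial in $n$ currents. Each term is at most $2 \|(Q\Omega)^\perp\|\, \|W\Omega\|$ in absolute value, where $\perp$ denotes the component orthogonal to $\Omega$. By temperedness $\|W\Omega\|$ grows at most polynomially in $R$. On the other hand $\|(Q\Omega)^\perp\|^2$ is the integral of $|R^n \tilde f_i(Rp)\, \tilde\alpha(Rp_0)|^2$ against a tempered measure supported in $p_0 \geq M$, where the tildes denote Fourier transforms. This decreases faster than any power of $R$. Letting $R \to \infty$ gives $k = 0$.

For (3), Theorem \ref{T:central} allows us to compute $K_\xi \in \cB$ in either open set. By Proposition \ref{P:scalar} the results are $2\pi i$ times the two central charges.
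\end{proof}

Part (3) is a form of the Adler--Bardeen theorem \cite{AdlBar} which needs no expansion in the coupling. If an interaction is switched on in part of spacetime and the conserved current persists, then $K_\xi$ keeps its free value in the interacting region. Taking for $\cT'$ the theory with zero current shows that a current with $k \neq 0$ cannot end at a boundary which preserves the symmetry. For physical arguments to this effect see \cite{ThoWan}.

\begin{example}
Let $n = 3$ and $G = SU(N_f)$ with $N_f \geq 3$. Suppose that a Wightman theory has as a short distance scaling limit $N_c \geq 1$ free Weyl fields of positive chirality in the defining representation. This is what asymptotic freedom predicts for the chiral flavour currents of massless QCD. Then $k = N_c$ on the generator of $\pi_5(G)$, and the theory has no mass gap. If a long distance scaling limit consists of free Weyl fields, their net cubic anomaly coefficient is $N_c$.
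\end{example}

\subsection{Lattice systems}

A \emph{symmetric lattice system} consists of a finite dimensional $\ZZ_2$-graded Hilbert space at each site $v \in \ZZ^n$, an even unitary representation of $G$ on it with generators $q_v(x)$, and an interaction. The interaction assigns to each finite set $X \subset \ZZ^n$ an even, self-adjoint, $G$-invariant operator $h_X$ supported in $X$. We fix constants $C, \mu > 0$ and require for all $v$ that
\begin{equation}
\label{eq:short-range}
\|q_v(e_a)\| \leq C, \qquad \sum_{X \ni v} \|h_X\|\, e^{\mu \diam X} \leq C.
\end{equation}
This includes fermions, spins and finite volumes, and translation invariance is not assumed. The interaction generates a $G$-equivariant dynamics $\tau_t$. The Lieb--Robinson bound \cite{HasKom, NSY} provides $C', \mu', c > 0$, depending only on $C$, $\mu$ and $n$, such that
\begin{equation}
\label{eq:LR}
\|[\tau_t(O), O']\| \leq C' |X|\, \|O\|\, \|O'\|\, e^{-\mu'(\dist(X,X') - c|t|)}
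\end{equation}
for even operators $O$ and $O'$ supported in $X$ and $X'$.

Suppose that for each $R$ in a sequence tending to infinity we are given such a system, with the same $C$ and $\mu$. We think of $1/R$ as the lattice spacing. The smeared charge density is
$$
Q_R(f, \alpha, x) = \int \alpha(t) \sum_v f(v/R)\, \tau_{Rt}(q_v(x))\, dt, \qquad f \in C_c^\infty(\RR^n).
$$

\begin{theorem}
\label{T:lattice}
Suppose that in some states of these systems the expectation values of
$$
Q_R(f_1, \alpha, x_1) \cdots Q_R(f_m, \alpha, x_m)
$$
converge, for all $f_i$, $x_i$ and $\alpha$, to the vacuum expectation values of the products $J(f_1 \alpha\, dt, x_1) \cdots J(f_m \alpha\, dt, x_m)$ in a Wightman theory. Then this theory has central charge zero.

In particular, in $3+1$ dimensions the four-point function of the charge density cannot converge to that of Weyl fermions with a non-zero cubic anomaly.
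\end{theorem}

\begin{proof}
We construct a current in which the interaction is switched off in the past. Choose a smooth function $s(t)$ with $0 \leq \dot s \leq 1$, equal to $t$ for $t \geq 0$ and constant for $t \leq -1$. Choose a site $v_X$ in each non-empty $X$. For a test form $A$, let $A_{X,v}(t)$ be its integral at time $t$ along the segment from $v_X/R$ to $v/R$. Define
$$
J_R(A,x) = \int \tau_{Rs(t)} \Big( \sum_v A_t(t, v/R)\, q_v(x) + R \dot s(t) \sum_X \sum_{v \in X} A_{X,v}(t)\, i[h_X, q_v(x)] \Big)\, dt.
$$
By \eqref{eq:short-range} its norm grows at most polynomially in $R$. Let $\cB$ be the algebra of sequences of observables, one from each system, whose norms grow at most polynomially, modulo those whose norms decrease faster than every power of $R$. We claim that $(J_R)$ is a current with values in $\cB$, for the speed $c$ of \eqref{eq:LR}.

Since $h_X$ is invariant, $\sum_{v \in X} [h_X, q_v(x)] = 0$. So for $A = d\lambda$ the integrand is the time derivative of $\tau_{Rs(t)} \big( \sum_v \lambda(t, v/R)\, q_v(x) \big)$. This proves condition (1) of Definition \ref{D:current}.

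If $A$ and $A'$ have separated supports, then $|y - y'| - c|t - t'| \geq 3\epsilon$ on them for some $\epsilon > 0$. The terms with $\diam X > \epsilon R$ have exponentially small total norm by \eqref{eq:short-range}. The remaining terms lie within distance $\epsilon R$ of the dilated supports. As $|s(t) - s(t')| \leq |t - t'|$, their commutators are exponentially small by \eqref{eq:LR}. This proves condition (2).

The operators $q_v(x')$ and $i[h_X, q_v(x')]$ transform in the adjoint representation under the total charge $\sum_v q_v(x)$, which commutes with the dynamics. So condition (3) holds exactly when $\chi$ is replaced by $1$. The contribution of $1 - \chi$ is a sum of commutators outside the light cone, and it is exponentially small by the estimates just used. This proves the claim.

We now compute $K_\xi \in \cB$ in two ways. Suppose first that $\alpha$ is supported in $t < -1$. Then $J_R(f_i \alpha\, dt, x)$ is the image of $\sum_v f_i(v/R) q_v(x)$ under an automorphism which does not depend on $i$ or $x$. The commutator
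$$
\Big[\sum_v f_i(v/R) q_v(x), \sum_v f_j(v/R) q_v(x')\Big] = \sum_v (f_i f_j)(v/R)\, q_v([x,x'])
$$
is symmetric in $i$ and $j$. Hence the homomorphism $\phi$ of Section \ref{sec:Lie} annihilates $[I(x), I(x')]$, and with it all of $F_m$. Thus $K_\xi = 0$.

Suppose next that $\alpha$ is supported in $t > 0$, and is short for $f$ both for the speed $c$ and for the speed of light of the limit theory. Then $J_R(f_i \alpha\, dt, x) = Q_R(f_i, \alpha, x)$. By Theorem \ref{T:central} we again have $K_\xi = 0$ in $\cB$, which means that
$$
\big\| z_\xi \big( Q_R(f_1, \alpha, \cdot), \dots, Q_R(f_m, \alpha, \cdot) \big) \big\| \to 0.
$$
By hypothesis the expectation values of these operators converge to $2\pi i\, k(\xi)$. Therefore $k(\xi) = 0$. The last statement follows from Theorem \ref{T:Weyl}.
\end{proof}

The states in Theorem \ref{T:lattice} need not be ground states, and nothing is assumed about the fermion fields or about correlations at the scale of the lattice. For instance, no system of this kind has as its continuum limit a single Weyl field in the $\mathbf{5}$ or the $\mathbf{10}$ of $SU(5)$, whatever interactions are used to remove the doublers. The theorem places no restriction on $\overline{\mathbf{5}} \oplus \mathbf{10}$, for which $k = 0$.

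\subsection{Conclusion}

The value of the FMS class on $\pi_{n+2}(G)$ can be computed with no background field, from a commutator which exists in any theory with a current. Two problems remain open.

Firstly, $k$ is an integer for free fields, and hence for any theory related to them as in Theorem \ref{T:matching}. We do not know whether it is an integer in every Wightman theory. This would be the higher dimensional analogue of the quantisation of the level, and it presumably requires a version of Theorem \ref{T:central} for groups of local symmetries in the spirit of \cite{KapXu}.

Secondly, products of invariant polynomials vanish on $\pi_{n+2}(G)$, so the anomalies which they describe are not detected by $k$. The cubic anomaly of $U(1)$ in $3+1$ dimensions is of this kind. To reach it one would need to realise the higher generators of the algebra of \cite{AleSev}, and Definition \ref{D:current} does not provide them. It would be interesting to know what further hypothesis on a current does.

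\end{document}
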